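\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\fin}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\title{On maximizing measures of toral automorphisms and the problem of typical periodic optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

For a hyperbolic map, the invariant measure which maximizes the mean of a typical H\"older function is carried by a periodic orbit. We determine the ergodic automorphisms of the torus which have this property: they are exactly the hyperbolic ones. For each of the others we construct an invariant set without periodic points which carries the maximizing measure of a whole open set of H\"older functions.

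The prediction that optimal orbits of chaotic systems are typically periodic goes back to Hunt and Ott \cite{hunt-ott} and to Yuan and Hunt \cite{yuan-hunt}; see the survey \cite{jenkinson}. In the H\"older and Lipschitz classes it was proved by Contreras \cite{contreras} for expanding maps, and by Huang, Lian, Ma, Xu and Zhang \cite{hlmxz} for a class of maps containing the transitive Anosov diffeomorphisms. The problem of typical periodic optimization is to decide how far this extends.

The property can of course fail for lack of periodic orbits, so the significant case is the one where the periodic measures are dense among the invariant measures. The first counterexamples in that case are recent. Huang, Jenkinson, Xu and Zhang found a shift space \cite{hjxz1} and then certain beta-shifts \cite{hjxz2}, and there is a related result for the Gauss map \cite{hjl}. These systems are symbolic or discontinuous, and we know of no earlier example among diffeomorphisms.

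The ergodic automorphisms of the torus are a classical test of what survives without hyperbolicity. They are Bernoulli \cite{katznelson}, H\"older functions mix at an exponential rate \cite{lind}, and the periodic measures are dense \cite{marcus}. To our knowledge the problem had not been decided for any of the non-hyperbolic ones. We settle it for all of them and for every exponent $0<\alpha\le1$, with no assumption of irreducibility or semisimplicity.

The paper is arranged as follows:

\vspace{0.5ex}
I. Locked measures

II. Construction of a locked measure without periodic points

\hspace{0.5cm} 1. Two words with nearly the same twisted sum

\hspace{0.5cm} 2. A hierarchy of words

\hspace{0.5cm} 3. The invariant set

\hspace{0.5cm} 4. Ergodic sums along a word

\hspace{0.5cm} 5. Orbits near the invariant set

III. The case of smooth functions

\vspace{0.5ex}
The first part reduces the question to an inequality for ergodic sums and states the results. Inequalities of this type hold around any periodic orbit, and they explain why periodic maximizing measures resist perturbation (cf.\ \cite{yuan-hunt}, \cite{bochi-zhang}). That a non-periodic measure can do the same, in the presence of many periodic orbits, is the phenomenon found in \cite{hjxz1} and \cite{hjxz2}.

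The second part proves the inequality and is self-contained. As in Lindenstrauss and Schmidt \cite{ls}, an orbit is described by a sequence of digits together with a coordinate in the central space. We choose the digits so that two things happen together. All H\"older functions of mean zero have bounded ergodic sums, and the central coordinate records the position in a hierarchy of words. An orbit which departs from the hierarchy acquires a central error. This error does not decay, and so it costs more than the departure can gain.

The third part shows that the property also fails in $C^r$ for large $r$. This is easier, and rests on the cohomological equation over a Diophantine rotation (compare \cite{massart} for Lagrangian systems).

\section{Locked measures}

Let $A\in GL_d(\Z)$ act on $\T^d=\R^d/\Z^d$. It is {\em ergodic} if no eigenvalue is a root of unity, and {\em hyperbolic} if no eigenvalue has modulus one. We write $|\cdot|$ for the Euclidean norm and $\dist$ for the induced distance on $\T^d$. For $0<\alpha\le1$, the space $C^\alpha$ has the norm $\|f\|_\infty+[f]$, where
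$$[f]=\sup_{x\ne x'}\frac{|f(x)-f(x')|}{\dist(x,x')^\alpha}.$$

Let $Q(f)$ be the maximum of $\int f\,d\nu$ over the invariant probability measures $\nu$. A measure which attains it is {\em maximizing}. The uniform measure on a periodic orbit is called {\em periodic}. The map $A$ has {\bf typical periodic optimization} in a space of functions if an open dense set of these functions have a periodic maximizing measure. A measure is {\bf locked} in $C^\alpha$ if it is the unique maximizing measure of every function in some nonempty open subset of $C^\alpha$.

\begin{lemma}\label{lock}
Let $K$ be a compact invariant set and $\mu$ an invariant probability measure on $K$. Suppose that for all $f\in C^\alpha$, $x\in\T^d$ and $T\ge1$
\begin{equation}\label{main}
\Big|\sum_{t<T}f(A^tx)-T\int f\,d\mu\Big|\le C[f]\Big(1+\sum_{t<T}\dist(A^tx,K)^\alpha\Big).
\end{equation}
Then $\mu$ is locked in $C^\alpha$.
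\end{lemma}

\noindent{\bf Proof}. Put $\phi=\dist(\cdot,K)^\alpha\in C^\alpha$. Integrate (\ref{main}) against an invariant $\nu$, divide by $T$ and let $T\to\infty$. This gives
$$\Big|\int f\,d\nu-\int f\,d\mu\Big|\le C[f]\int\phi\,d\nu .$$
In particular $\int\phi\,d\nu>0$ if $\nu\neq\mu$. For $g=f-\phi$ with $C[f]<1$ and for $\nu\ne\mu$, we get
$$\int g\,d\nu-\int g\,d\mu\le-(1-C[f])\int\phi\,d\nu<0 .$$
These functions $g$ form an open set.\fin

\begin{theorem}\label{thm}
Suppose that $A$ has an eigenvalue of modulus one which is not a root of unity, and let $0<\alpha\le1$. There are a compact invariant set $K$ without periodic points, an invariant probability measure $\mu$ on $K$ and a constant $C$ for which (\ref{main}) holds.

Moreover, given a point $y\in\T^d$ of finite order, $\mu$ can be taken arbitrarily close, in the weak topology, to the periodic measure of $y$.
\end{theorem}

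The proof occupies section 2.

\begin{corollary}
Let $A$ be ergodic and $0<\alpha\le1$.

a) $A$ has typical periodic optimization in $C^\alpha$ if and only if it is hyperbolic.

b) If $A$ is not hyperbolic, the locked measures whose support contains no periodic point are dense among all invariant probability measures.
\end{corollary}

\noindent{\bf Proof}. By \cite{hlmxz}, a transitive Anosov diffeomorphism has typical periodic optimization in $C^\alpha$. This covers the hyperbolic case. In the other case theorem \ref{thm} and lemma \ref{lock} give a locked measure which is not periodic.

For b), Marcus \cite{marcus} proved that the periodic measures of an ergodic automorphism are dense among its invariant probability measures. Every periodic point has finite order, since $A^n-I$ is nonsingular for $n\geq1$. The second assertion of the theorem therefore applies to each of them.\fin

\noindent{\bf Example}. The companion matrix of $X^4-X^3-X^2-X+1$ is ergodic and has two eigenvalues of modulus one. It defines an analytic, exponentially mixing diffeomorphism of $\T^4$ whose periodic measures are dense. Yet an open set of Lipschitz functions have no periodic maximizing measure.

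\medskip
\noindent{\bf Remark}. The inequality (\ref{main}) is a statement about coboundaries. Put $g=f-\int f\,d\mu-C[f]\dist(\cdot,K)^\alpha$. Then $u=\sup_{T\ge0}\sum_{t<T}g\circ A^t$ is bounded, and
$$f\le\int f\,d\mu+u-u\circ A+C[f]\dist(\cdot,K)^\alpha .$$

\section{Construction of a locked measure without periodic points}

All words are written with the letters $0$ and $1$, and are indexed from $0$. We say that two words of length $L$ {\em differ across} $t$ if they differ somewhere on $[0,t)$ and also somewhere on $[t,L)$.

\subsection{Two words with nearly the same twisted sum}

One construction will be repeated at infinitely many levels, and its constants must not depend on the level. This is the purpose of the following notion. Given an integer $N\ge20$, a complex number $\xi$ of modulus one is {\em $N$-good} if
$$|\xi^q-1|\ge N^{-3}\qquad\mbox{for }1\le q\le N .$$

\begin{lemma}\label{primes}
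If $\xi$ is $N$-good, there are at most two primes $M\in(N/2,N]$ such that $\xi^M$ is not $N$-good.
\end{lemma}

\noindent{\bf Proof}. Write $\xi=e^{2i\pi\gamma}$. For each such prime there are integers $p$ and $1\le q\le N$ with $|\xi^{qM}-1|<N^{-3}$ and $|qM\gamma-p|<N^{-3}$. For two of these primes, $|pq'M'-p'qM|<2/N<1$. All the fractions $p/(qM)$ are therefore equal.

Let $D\le N^2$ be their reduced denominator. Then $D\gamma$ is at least as close to an integer as $qM\gamma$, so $|\xi^D-1|<N^{-3}$ and hence $D>N$. Since $D$ divides $qM$ but not $q$, it is divisible by $M$. Three such primes would give $D>N^3/8>N^2$.\fin

We shall use a variant of Prouhet's products \cite{prouhet}:
$$G_r(X)=\prod_{j=0}^{r-1}\big(1-X^{4^r+2^j}\big).$$
Its monomials correspond to the subsets $S$ of $\{0,\dots,r-1\}$ and have the distinct exponents $4^r|S|+\sum_{j\in S}2^j$. Thus $G_r=G_r^+-G_r^-$, where $G_r^\pm$ have coefficients $0$ or $1$ and no common monomial. The zero of $G_r$ at $1$ has order exactly $r$. A {\em truncation} of $G_r$ is the sum of its monomials of degree less than a given bound.

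\begin{lemma}\label{trunc}
A truncation of $G_r$ other than $0$ and $G_r$ vanishes at $1$ to order at most one.
\end{lemma}

\noindent{\bf Proof}. For some $1\le l\le r$, the truncation $H$ involves all the sets with $|S|<l$, a proper and possibly empty part of those with $|S|=l$, and no others. If $l=r$, then $H(1)=\pm1$. If $l<r$ and $H(1)=0$, we may subtract $4^rl$ from each exponent when we compute $H'(1)$. Hence, with $|R|<4^r$,
$$H'(1)=-4^r\sum_{j<l}(-1)^j\binom rj(l-j)+R=(-1)^l4^r\binom{r-2}{l-1}+R\ne0 .$$
\fin

\begin{proposition}\label{words}
Let $m,b\ge1$ be integers and $a=36m+4$. Let $N$ be large enough in terms of $m$ and $b$, and let $\Xi$ be a family of $m$ numbers which are $N$-good. There exist $M\in(N/2,N]$ and two distinct words $u^0,u^1$ of length $M$ with the following properties.

Both words begin and end with $0$, and they have the same number of ones. For each $\xi\in\Xi$, the number $\xi^M$ is $N$-good, and the numbers $\zeta(s,i)$, $s\in\{0,1\}$, $0\le i\le M$, defined by
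$$\zeta(s,i+1)=\xi\,\zeta(s,i)+u^s_i,\qquad\zeta(0,0)=\zeta(1,0)=\zeta(0,M),$$
satisfy:

a) $|\zeta(s,i)|\le N^4$;

b) $N^{-10mb}\le|\zeta(1,M)-\zeta(0,M)|\le N^{-b}$;

c) if $|\zeta(s,i)-\zeta(s',i')|<N^{-a}$, then $i\equiv i'\pmod M$ and the words $u^s,u^{s'}$ do not differ across $i$.
\end{proposition}

\noindent{\bf Proof}. For large $N$ there are more than $2m$ primes in $(N/2,N]$, so lemma \ref{primes} provides $M$. By Dirichlet's theorem on simultaneous approximation, there is $1\le q\le N^{1/2}$ such that, for every $\xi\in\Xi$, the numbers $x=\xi^{-q}$ and $\delta=|x-1|$ satisfy
$$N^{-3}\le\delta\le7N^{-1/(2m)} .$$
If $H$ is a fixed integer polynomial with a zero of order exactly $r\ge0$ at $1$, Taylor's formula gives, for large $N$,
\begin{equation}\label{taylor}
\delta^r/2\le|H(x)|\le C_H\delta^r .
\end{equation}

We first make a large family of polynomials whose values at $x$ are separated. Let $N'=\lfloor N^{1/(4m)}\rfloor$ and $g=1+\deg G_{12m}$. For $e\in\{0,\dots,N'\}^{12m}$ put
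$$F_e(X)=\sum_{r=1}^{12m}\ \sum_{j=0}^{N'-1}X^{g((r-1)N'+j)}\,G_r^{\pm}(X),$$
where the sign is $+$ if $j<e_r$ and $-$ otherwise. There are at least $N^3$ indices $e$. Each $F_e$ has coefficients $0$ or $1$ and degree $O(N')$.

Since $N'\delta=o(1)$, all the powers of $x$ which occur are $1+o(1)$. Let $e\ne e'$, and let $r$ be the first index with $e_r\ne e'_r$. By (\ref{taylor}), the terms of index $r$ in $F_e(x)-F_{e'}(x)$ have a sum of modulus at least $\delta^r/4$. The later terms contribute $O(N'\delta^{r+1})=o(\delta^r)$. Hence
\begin{equation}\label{sepF}
|F_e(x)-F_{e'}(x)|\ge N^{-36m}/5 .
\end{equation}

To write a polynomial $F$ with coefficients $0$ or $1$ in an interval starting at $j_0$ means to put ones at the places $j_0+qn$, where $n$ runs over its exponents. The sum of $u_j\xi^{-j}$ over that interval is then $\xi^{-j_0}F(x)$.

Put $k=3mb$ and take four disjoint intervals $J_0,\dots,J_3$ in $[1,M-2]$, long enough for what follows. There is room for them because $qN'=o(N)$. In $J_0$ write $G_k^-$ for $u^0$ and $G_k^+$ for $u^1$. In $J_1,J_2,J_3$ write, for both words, three polynomials $F_e$ whose indices are chosen independently and uniformly. All other letters are $0$. The words have the same number of ones because $G_k(1)=0$.

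Let $\langle n\rangle\in[0,M)$ be the residue of $n$ modulo $M$. The solution of the recurrence is
\begin{align*}
\zeta(0,i)&=\frac1{1-\xi^M}\sum_{j<M}u^0_j\,\xi^{\langle i-1-j\rangle},\\
\zeta(1,i)&=\zeta(0,i)+\sum_{j<i}(u^1_j-u^0_j)\,\xi^{i-1-j}.
\end{align*}
Thus $|\zeta(s,i)|\le(N-2)N^3+N$, which gives a). The modulus of $\zeta(1,i)-\zeta(0,i)$ is that of a truncation of $G_k$ at $x$. For $i=M$ it is $|G_k(x)|$, and (\ref{taylor}) gives b). If the two words differ across $i$, it is at least $N^{-3}/2$ by lemma \ref{trunc}. This proves c) when $i\equiv i'$.

Suppose now that $i\not\equiv i'$. One of the intervals $J_1,J_2,J_3$ is contained in $[0,i)$ or in $[i,M)$, and also in $[0,i')$ or in $[i',M)$. Fix the choices made in the other two, and let $e$ be the index chosen in this one. Then
$$\zeta(s,i)-\zeta(s',i')=B\,F_e(x)+B',\qquad|B|=\frac{|\xi^n-1|}{|1-\xi^M|}\ge\frac{N^{-3}}2,$$
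where $0<n<M$, and $B,B'$ do not depend on $e$. By (\ref{sepF}), at most one $e$ makes the modulus less than $N^{-a}$. The probability that c) fails for some $\xi,s,s',i,i'$ is therefore at most $4m(N+1)^2N^{-3}<1$.\fin

\subsection{A hierarchy of words}

Write $\R^d=E^s\oplus E^c\oplus E^u$, according as the eigenvalues have modulus $<1$, $=1$ or $>1$, and correspondingly $v=v^s+v^c+v^u$. Fix $0<\theta<1$ such that $A^j$ on $E^s$ and $A^{-j}$ on $E^u$ have norm $O(\theta^j)$.

Let $P$ be the minimal polynomial of the eigenvalue given in theorem \ref{thm}. Let $\Lambda$ be the set of its roots of modulus one, and $m$ their number. None of them is a root of unity. By Kronecker's theorem and since $P(0)=\pm1$, the polynomial $P$ also has a root $\kappa$ with $|\kappa|<1$.

Let $V$ be the real span of the orbit of a nonzero integer vector in $\ker P(A)$. The characteristic polynomial of $A$ on $V$ is $P$. Fix a complex eigenbasis of $V$, and denote the coordinates of $z\in V$ by $z_\lambda$. Since $P$ is irreducible, the orbit of any nonzero $v\in V\cap\Z^d$ spans $V$, so no coordinate of $v$ vanishes. The map $v\mapsto v^c$ thus embeds the lattice $V\cap\Z^d$ in the space $E=V\cap E^c$, whose dimension is smaller than that of $V$. Consequently $v^c$ can be nonzero and arbitrarily small.

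On $E$ we use the norm $\|z\|=\max_{\lambda\in\Lambda}|z_\lambda|$, for which $A$ is an isometry. We extend it to a norm on $E^c$. On this larger space $A$ may have Jordan blocks, and the next lemma will replace the isometry.

\begin{lemma}\label{remez}
There is a constant $C_A$ with the following property. If $0<\rho\le 1$ and the set $S\subset\{0,\dots,L\}$ has at least $\max(\rho L,2d)$ elements, then for all $z\in E^c$
$$\max_{0\le t\le L}\|A^tz\|\le C_A\,\rho^{-d}\max_{t\in S}\|A^tz\| .$$
\end{lemma}

\noindent{\bf Proof}. In a Jordan basis, each coordinate of $A^tz$ has the modulus of a polynomial in $t$ of degree less than $d$. Choose $d$ points of $S$ at mutual distances at least $\lfloor|S|/d\rfloor\ge\rho L/(2d)$, and apply Lagrange's interpolation formula.\fin

We now fix the parameters, in this order. First,
$$a=36m+4,\qquad c=2d+5,\qquad b\ge\max(a+c+2,\,2/\alpha),$$
with $b$ an integer. Next we take $N\ge\max(m+1,\,6\cdot4^dC_A)$, large enough for proposition \ref{words}. Let $y\in\T^d$ have finite order $q_0$, and let $0<\varepsilon\le1/(4q_0)$. We choose a nonzero $v\in V\cap\Z^d$ such that
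\begin{equation}\label{small}
|z|<\varepsilon\quad\mbox{whenever }z\in E\mbox{ and }\|z\|\le3N^4\|v^c\| .
\end{equation}

Let $\sigma$ be the left shift on $\{0,1\}^\Z$, and put
$$h(\omega)=\sum_{j\ge1}\omega_{-j}A^{j-1}v^s-\sum_{j\ge0}\omega_jA^{-j-1}v^u .$$
Then $h(\sigma\omega)=Ah(\omega)+\omega_0(v^s+v^u)$. Finally we choose $L_0\ge8dN^2$, a multiple of the period of $y$, such that:

(i) $\lambda^{L_0}$ is $N$-good for every $\lambda\in\Lambda$;

(ii) $|\kappa|+|\kappa|^{L_0}/(1-|\kappa|)<1$;

(iii) for all but at most $\varepsilon L_0$ residues $\tau$ modulo $L_0$, we have $|h(\omega)|<\varepsilon$ whenever $\omega$ vanishes outside $-\tau+L_0\Z$.

\noindent Conditions (ii) and (iii) hold for all large $L_0$. The points of the circle which are not $N$-good form a finite union of arcs, of normalized measure at most $N^{-2}<1/m$. By equidistribution of irrational rotations, (i) holds for infinitely many multiples of the period.

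The {\em trajectory} of a word $w$ from a point $z(0)\in E$ is defined by
$$z(t+1)=Az(t)+w_tv^c .$$
We construct two words $w_n^0,w_n^1$ of length $L_n$, called the words of level $n$, and a point $o_n\in E$. Their trajectories $z_n^0,z_n^1$ from $o_n$ will satisfy
$$z_n^s(L_n)=o_n+s\Delta_n$$
for some $\Delta_n\in E$, and the numbers $\lambda^{L_n}$ will be $N$-good. We put $\eta_n=\|\Delta_n\|$.

At level $0$ take $w_0^0=00\cdots0$, $w_0^1=10\cdots0$ and $o_0=0$. Then $\eta_0=\|v^c\|$.

Given level $n$, apply proposition \ref{words} to the numbers $\lambda^{L_n}$, $\lambda\in\Lambda$. We obtain $M_n$ and two words $u^0,u^1$, whose dependence on $n$ is left implicit. Put $L_{n+1}=M_nL_n$, and form $w_{n+1}^s$ by replacing each letter $\ell$ of $u^s$ with $w_n^\ell$.

Let $\zeta_n(s,i)$ be the vector whose $\lambda$-coordinate is $\zeta(s,i)(\Delta_n)_\lambda$, where $\zeta(s,i)$ is computed with $\xi=\lambda^{L_n}$. It is real by conjugation symmetry. Put $o_{n+1}=o_n+\zeta_n(0,0)$. The word $w_n^\ell$ leads from $o_n+z$ to $o_n+A^{L_n}z+\ell\Delta_n$. Hence
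$$z_{n+1}^s(iL_n)=o_n+\zeta_n(s,i)\qquad(0\le i\le M_n).$$
The induction therefore continues, with $\Delta_{n+1}=\zeta_n(1,M_n)-\zeta_n(0,M_n)$. We also have
\begin{equation}\label{nest}
z_{n+1}^s(iL_n+t)=z_n^{u_i^s}(t)+A^t\zeta_n(s,i)\qquad(0\le i<M_n,\ 0\le t\le L_n).
\end{equation}
Parts a) and b) of the proposition give
\begin{equation}\label{sizes}
\|\zeta_n(s,i)\|\le N^4\eta_n,\qquad N^{-10mb}\eta_n\le\eta_{n+1}\le N^{-b}\eta_n .
\end{equation}
Since $N^{c+1}\eta_{n+1}<N^{-a}\eta_n$, part c), used in a largest coordinate of $\Delta_n$, gives
\begin{equation}\label{sep}
\begin{array}{l}
\mbox{if }\|\zeta_n(s,i)-\zeta_n(s',i')\|\le N^{c+1}\eta_{n+1},\mbox{ then }i\equiv i'\pmod{M_n}\\
\mbox{and }u^s,u^{s'}\mbox{ do not differ across }i.
\end{array}
\end{equation}

The central coordinate therefore determines the position inside a word.

\begin{lemma}\label{recog}
Let $0\le t,t'<L_n$ with $t\equiv t'\pmod{L_0}$. If $\|z_n^s(t)-z_n^{s'}(t')\|\le N^{c+1}\eta_n$, then $t=t'$ and the words $w_n^s,w_n^{s'}$ do not differ across $t$.
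\end{lemma}

\noindent{\bf Proof}. The case $n=0$ is clear, since the words of level $0$ differ in only one place. Assume the result at level $n$ and the hypothesis at level $n+1$. Write $t=iL_n+\tau$ and $t'=i'L_n+\tau'$ with $0\le\tau,\tau'<L_n$, and put $\ell=u_i^s$, $\ell'=u_{i'}^{s'}$. By (\ref{nest}) and (\ref{sizes}),
$$\|z_n^\ell(\tau)-z_n^{\ell'}(\tau')\|\le N^{c+1}\eta_{n+1}+2N^4\eta_n\le N^{c+1}\eta_n .$$
Hence $\tau=\tau'$, and $w_n^\ell,w_n^{\ell'}$ agree on $[0,\tau)$ or on $[\tau,L_n)$.

In the first case, follow both trajectories of level $n+1$ backwards for $\tau$ steps. They read the same letters, so their distance does not change. Thus (\ref{sep}) applies to $(s,i)$ and $(s',i')$. We get $i=i'$, and $u^s,u^{s'}$ agree on $[0,i)$ or on $[i,M_n)$.

In the second case, follow them forwards for $L_n-\tau$ steps. Then (\ref{sep}) applies to $(s,i+1)$ and $(s',i'+1)$. We get $i=i'$, and $u^s,u^{s'}$ agree on $[0,i+1)$ or on $[i+1,M_n)$.

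In each of these four situations $t=t'$, and $w_{n+1}^s,w_{n+1}^{s'}$ agree on $[0,t)$ or on $[t,L_{n+1})$.\fin

\subsection{The invariant set}

Both words of level $n+1$ begin and end with $w_n^0$. Hence there are a right-infinite word $w^+$ which begins with every $w_n^0$, and a left-infinite word $w^-$ which ends with every $w_n^0$.

Let $\Omega$ be the set of pairs $p=(\omega,(\tau_n)_{n\ge0})$ of the following kind. We have $\omega\in\{0,1\}^\Z$, $0\le\tau_n<L_n$ and $\tau_{n+1}\equiv\tau_n\pmod{L_n}$. For every $n$, cutting $\omega$ just before the places $-\tau_n+L_n\Z$ produces words of level $n$. The set $\Omega$ is compact and contains $(w^-w^+,0)$. The shift $\sigma$ acts on it as a homeomorphism, adding $1$ to each $\tau_n$ modulo $L_n$. It has no periodic point, because $L_n\to\infty$.

Let $w_n^{s_n}$, with $s_n=s_n(p)$, be the word of level $n$ which covers the place $0$. By (\ref{nest}) and (\ref{sizes}), $z_n^{s_n}(\tau_n)$ converges uniformly to a continuous function $z(p)$, and
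\begin{equation}\label{approx}
\|z(p)-z_n^{s_n}(\tau_n)\|\le2N^4\eta_n .
\end{equation}
With $n=0$, (\ref{small}) shows that $|z(p)|<\varepsilon$. The relation $z(\sigma p)=Az(p)+\omega_0v^c$ holds for the $n$-th approximation with an error at most $\eta_n$, and so it holds in the limit. Define
$$X(p)=h(\omega)+z(p)\in\R^d,\qquad\Pi(p)=A^{\tau_0}y+X(p)\in\T^d,\qquad K=\Pi(\Omega).$$
Then
\begin{equation}\label{lift}
X(\sigma p)=AX(p)+\omega_0v .
\end{equation}
Since $v\in\Z^d$ and $A^{L_0}y=y$, it follows that $\Pi\circ\sigma=A\circ\Pi$.

\begin{lemma}\label{embed}
The map $\Pi$ is a homeomorphism of $\Omega$ onto $K$. In particular $K$ has no periodic point.
\end{lemma}

\noindent{\bf Proof}. Suppose $\Pi(p)=\Pi(p')$. Then $q_0(X(\sigma^tp)-X(\sigma^tp'))\in\Z^d$ for all $t$. By (iii), there are arbitrarily large $t$ for which this vector has norm less than $4\varepsilon q_0\le1$, and hence vanishes. For such a $t$ its $\kappa$-coordinate gives
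$$\sum_{j\ge1}(\omega_{t-j}-\omega'_{t-j})\,\kappa^{j-1}=0 .$$
The coefficients are $0$ or $\pm1$, and at most two of any $L_0$ consecutive ones are nonzero. By (ii), a first nonzero term could not be cancelled by the others. Thus $\omega=\omega'$, and then $z(p)=z(p')$.

Since $\omega$ contains a one, $\tau_0=\tau'_0$. Finally (\ref{approx}) and lemma \ref{recog} give $\tau_n=\tau'_n$ for every $n$.\fin

Let $\mu$ be any invariant probability measure on $K$. Under the corresponding measure on $\Omega$, the residue $\tau_0$ is uniform. By (iii), $\dist(\Pi(p),A^{\tau_0}y)<2\varepsilon$ with probability at least $1-\varepsilon$. As $\varepsilon$ can be taken arbitrarily small, this gives the second assertion of theorem \ref{thm}. It remains to prove (\ref{main}).

\subsection{Ergodic sums along a word}

We may assume $[f]\le1$. From now on the constants in $O(\cdot)$ may depend on all the parameters chosen above, but not on $f$, on the level or on the orbit. Put
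$$\beta_n=L_n\eta_n^\alpha .$$
From (\ref{sizes}), $b\alpha\ge2$ and $L_n\ge2^n$ we get
\begin{equation}\label{beta}
\beta_{n+1}\le\beta_n/2,\qquad\beta_n=O(\beta_{n+1}),\qquad\theta^{\alpha L_{n}}=O(\beta_{n+1}).
\end{equation}

\begin{lemma}\label{sums}
There is a number $\bar f\in[\min f,\max f]$ with the following property. Let $n\ge1$, let $\omega$ carry the word $w_n^s$ on $[0,L_n)$, and let $z_t\in E^c$ satisfy $\|z_t-z_n^s(t)\|\le N^c\eta_n$ for $0\le t<L_n$. If this word is preceded in $\omega$ by a word of level $j\ge1$ and followed by a word of level $j'\ge1$, then
$$\sum_{t<L_n}f\big(A^ty+h(\sigma^t\omega)+z_t\big)=L_n\bar f+O(\beta_n+\beta_j+\beta_{j'}).$$
If nothing is assumed on one side, the same holds with $1$ in place of $\beta_j$ or $\beta_{j'}$.
\end{lemma}

\noindent{\bf Proof}. Let $S_n^s$ be the value of the sum for $\omega=w^-w_n^sw^+$ and $z_t=z_n^s(t)$. A sequence $\omega$ as in the statement agrees with this one on $[-L_{j-1},L_n+L_{j'-1})$. The two values of $h$ at time $t$ therefore differ by
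$$O\big(\theta^{t+L_{j-1}}+\theta^{L_n-t+L_{j'-1}}\big).$$
If nothing is assumed on one side, $L_{j-1}$ or $L_{j'-1}$ is replaced by $0$. By (\ref{beta}), the stated estimate holds with $S_n^s$ in place of $L_n\bar f$.

Apply this to the $M_n\le N$ words of level $n$ which make up the middle word of $w^-w_{n+1}^sw^+$, as (\ref{nest}) and (\ref{sizes}) allow. We obtain
$$S_{n+1}^s=\sum_{i<M_n}S_n^{u_i^s}+O(\beta_n).$$
The sum on the right does not depend on $s$, since $u^0$ and $u^1$ have the same number of ones. By (\ref{beta}), it follows that $S_n^1-S_n^0=O(\beta_n)$ for $n\ge2$. For $n=1$ this is trivial.

The same formula now gives $S_{n+1}^0/L_{n+1}=S_n^0/L_n+O(\eta_n^\alpha)$. As $\eta_n$ decreases geometrically, $S_n^0/L_n$ has a limit $\bar f$, and $S_n^s=L_n\bar f+O(\beta_n)$.\fin

\subsection{Orbits near the invariant set}

Let $C_1$ satisfy $\|Y^c\|\le C_1|Y|$ for $Y\in\R^d$, and let $|A|$ be the operator norm. Choose $\varrho>0$ such that $C_1\varrho\le\eta_1$ and $(1+|A|)\varrho<1/2$. By lemma \ref{embed} and compactness, we can also require that $\dist(\Pi(p),\Pi(p'))\le(1+|A|)\varrho$ implies
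\begin{equation}\label{cont}
\tau_1(p)=\tau_1(p'),\qquad s_1(p)=s_1(p'),\qquad|X(p)-X(p')|<1/2 .
\end{equation}

Put $d_t=\dist(A^tx,K)$, and suppose first that $d_t\le\varrho$ for $0\le t<T$. Choose $p_t\in\Omega$ and $Y_t\in\R^d$ such that
$$A^tx=A^{\tau_0(p_t)}y+Y_t\quad\mbox{in }\T^d,\qquad|Y_t-X(p_t)|=d_t .$$
Let $\omega_t$ be the letter of $p_t$ at the place $0$, and put $\omega_t=0$ outside $[0,T)$.

For $t<T-1$, (\ref{cont}) applies to $\sigma p_t$ and $p_{t+1}$. So $\tau_1(p_t)$ increases by $1$ modulo $L_1$ at each step, and $s_1(p_t)$ can change only when $\tau_1$ returns to $0$. It follows that $Y_{t+1}-AY_t-\omega_tv$ is an integer vector. By (\ref{lift}) and (\ref{cont}) its norm is less than $1$, so it vanishes.

The central components $z_t=Y_t^c$ thus satisfy
\begin{equation}\label{central}
z_{t+1}=Az_t+\omega_tv^c,\qquad\|z_t-z(p_t)\|\le C_1d_t ,
\end{equation}
where the first relation also serves to define $z_T$. The vectors $Y_t-z_t-h(\sigma^t\omega)$ form a bounded orbit segment of $A$ in $E^s\oplus E^u$. They are therefore $O(\theta^t+\theta^{T-t})$, and
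\begin{equation}\label{replace}
\sum_{t<T}f(A^tx)=\sum_{t<T}f\big(A^{\tau_0(p_t)}y+h(\sigma^t\omega)+z_t\big)+O(1).
\end{equation}

For $n\ge1$, an {\em $n$-block} is an interval $[t_0,t_0+L_n)\subset[0,T)$ such that $\tau_0(p_{t_0})=0$, the sequence $\omega$ carries a word $w_n^\ell$ on it, and
$$\|z_{t_0+t}-z_n^\ell(t)\|\le N^c\eta_n\qquad(0\le t<L_n).$$
A {\em run} is a succession of adjacent $n$-blocks. By the above, (\ref{approx}) and (\ref{central}), the interval $[0,T)$ is a run of $1$-blocks, apart from fewer than $L_1$ times at each end.

The {\em test times} of an $n$-block are the times $t_0+t$ such that $w_n^0,w_n^1$ differ across $t$. There are at least $L_{n-1}\ge L_n/N$ of them, because the words $u^0,u^1$ differ in at least two places. We call the block {\em cheap} if $C_1d_{t_0+t}\le\eta_{n+1}$ for at least half of its test times, and {\em expensive} otherwise. By (\ref{sizes}), an expensive $n$-block $B$ satisfies
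\begin{equation}\label{expensive}
\beta_n=O\Big(\sum_{t\in B}d_t^\alpha\Big).
\end{equation}

\begin{lemma}\label{group}
After removing fewer than $N$ blocks at each end, a run of cheap $n$-blocks can be grouped into a run of $(n+1)$-blocks, possibly empty.
\end{lemma}

\noindent{\bf Proof}. Consider a cheap block which starts at $t_0$ and carries $w_n^\ell$. Let $t_0+t$ be a test time with $C_1d_{t_0+t}\le\eta_{n+1}$, and put $p=p_{t_0+t}$. We have $\tau_n(p)\equiv t\pmod{L_0}$, and by (\ref{approx}) and (\ref{central})
$$\|z_n^\ell(t)-z_n^{s_n(p)}(\tau_n(p))\|\le N^c\eta_n+\eta_{n+1}+2N^4\eta_n\le N^{c+1}\eta_n .$$
Lemma \ref{recog} gives $\tau_n(p)=t$. Since this is a test time, it also gives $s_n(p)=\ell$. Write $s=s_{n+1}(p)$ and $\tau_{n+1}(p)=iL_n+t$. Then $u_i^s=\ell$, and (\ref{approx}) at level $n+1$ gives
$$\|z_{t_0+t}-z_{n+1}^s(iL_n+t)\|\le3N^4\eta_{n+1}.$$

There are at most $2N$ pairs $(s,i)$, so one of them occurs for at least $L_n/(4N^2)\ge2d$ values of $t$. Call it the {\em label} of the block. For this pair both trajectories read the word $w_n^\ell$, and their difference has the form $A^tz$ with $z\in E^c$. Lemma \ref{remez} and the choice of $N$ give, for all $0\le t\le L_n$,
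\begin{equation}\label{label}
\|z_{t_0+t}-z_{n+1}^s(iL_n+t)\|\le3C_A(4N^2)^dN^4\eta_{n+1}\le\tfrac12N^c\eta_{n+1}.
\end{equation}

Suppose that the next block has the label $(s',i')$. Using (\ref{label}) for both blocks at their common endpoint, we find
$$\|\zeta_n(s,i+1)-\zeta_n(s',i')\|\le N^c\eta_{n+1}.$$
By (\ref{sep}), $i'\equiv i+1\pmod{M_n}$, and $s'=s$ if $u^0,u^1$ differ across $i+1$. After trimming its ends, the run therefore splits into groups with labels
$$(s^{(0)},0),\ (s^{(1)},1),\ \dots,\ (s^{(M_n-1)},M_n-1).$$

Let $i_-$ and $i_+$ be the first and last places where $u^0$ and $u^1$ differ. Within one group, $s^{(i)}$ has a constant value $s$ for $i_-\le i\le i_+$. For the other $i$ we have $u_i^0=u_i^1$, so the group carries the word $w_{n+1}^s$. On the blocks with $i<i_-$ the trajectories $z_{n+1}^0$ and $z_{n+1}^1$ coincide, and on those with $i>i_+$ their distance is $\eta_{n+1}$. By (\ref{label}), $z_t$ stays within $N^c\eta_{n+1}$ of the trajectory $z_{n+1}^s$ throughout the group, which is thus an $(n+1)$-block.\fin

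\noindent{\bf End of the proof of theorem \ref{thm}}. Start from the run of $1$-blocks, and suppose that at stage $n$ we hold $r_n$ disjoint runs of $n$-blocks. Set aside the expensive blocks, $k_n$ in number. At most $r_n+k_n$ runs of cheap blocks remain. Apply lemma \ref{group} to each of them, and set aside the blocks removed at the ends.

Then $r_1\le1$ and $r_{n+1}\le r_n+k_n$. The number $l_n$ of blocks set aside at stage $n$ satisfies
$$l_n\le k_n+2N(r_n+k_n)\le3N(1+k_1+\dots+k_n).$$
The process ends once $L_n>T$. The blocks set aside at the various stages form a partition of the initial run. In particular the expensive ones are pairwise disjoint, and (\ref{beta}) and (\ref{expensive}) give
$$\sum_nl_n\beta_n\le6N\Big(\beta_1+\sum_nk_n\beta_n\Big)=O\Big(1+\sum_{t<T}d_t^\alpha\Big).$$

Apply lemma \ref{sums} to every block of this partition. The term $\beta_n$ of a block appears at most three times: once for the block itself and once for each neighbour. The two ends of $[0,T)$ contribute $O(1)$. With (\ref{replace}), this yields
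\begin{equation}\label{final}
\sum_{t<T}f(A^tx)=T\bar f+O\Big(1+\sum_{t<T}d_t^\alpha\Big).
\end{equation}

Now let the orbit segment be arbitrary, and let $k$ be the number of times at which $d_t>\varrho$. Each of these contributes $\bar f+O(1)$. The other times form at most $k+1$ intervals, and (\ref{final}) applies to each. Since $k\le\varrho^{-\alpha}\sum_{t<T}d_t^\alpha$, the estimate (\ref{final}) holds for all $x$ and $T$.

Integrating it against $\mu$ and letting $T\to\infty$ shows that $\bar f=\int f\,d\mu$. This proves (\ref{main}).\fin

\noindent{\bf Remark}. The exponent enters the construction only through the condition $b\alpha\ge2$. The same measure is therefore locked in $C^{\alpha'}$ for every $\alpha'\in[\alpha,1]$.

\section{The case of smooth functions}

The open sets furnished by lemma \ref{lock} are centred at functions which are not differentiable on $K$. For smooth functions we use instead the small invariant tori in $E^c$.

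We need the following consequence of Baker's bounds for linear forms in logarithms (\cite{baker}, chapter 3). If $\lambda_1,\dots,\lambda_p$ are nonzero algebraic numbers, there is $B$ such that, for $k\in\Z^p$, the product $\lambda^k=\lambda_1^{k_1}\cdots\lambda_p^{k_p}$ satisfies
\begin{equation}\label{baker}
\lambda^k=1\qquad\mbox{or}\qquad|\lambda^k-1|\ge(2+|k|)^{-B}.
\end{equation}

\begin{theorem}
Let $A$ be ergodic and not hyperbolic. There are an integer $r$ and a function $\phi\in C^\infty(\T^d)$ such that no function close enough to $\phi$ in $C^r$ has a periodic maximizing measure. Hence typical periodic optimization fails in $C^{r'}$ for $r\le r'\le\infty$.
\end{theorem}

\noindent{\bf Proof}. On $E^c$ write $A=DU=UD$, with $D$ semisimple and $U$ unipotent. In this proof $E^c$ carries a Euclidean norm invariant under $D$. Let $z=z'+z''$ be the orthogonal decomposition with $z'\in\ker(U-I)$. Then $|z''|=O(|(U-I)z|)$.

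Let $W$ be the set of points $y+z$ with $y\in E^s\oplus E^u$, $z\in E^c$ and $|y|,|z|<\varepsilon$. Take $\varepsilon$ so small that $W\cup AW$ has diameter less than $1$ in $\R^d$. Then $W$ embeds in $\T^d$, and orbit segments of the torus contained in $W$ are linear orbit segments. Put
$$\phi(y+z)=\chi(|y|)\,\chi(|z''|)\,\chi_1(|z'|)\quad\mbox{on }W,\qquad\phi=0\quad\mbox{elsewhere}.$$
Here $\chi$ and $\chi_1$ are smooth, take values in $[0,1]$ and vanish on $[\varepsilon/2,\infty)$. Near $0$ we require $\chi=1$ and $\chi_1=0$, and we require $\max\chi_1=1$. Let $f=\phi+\psi$ with $\|\psi\|_{C^r}\le\delta$.

Let $\lambda_1^{\pm1},\dots,\lambda_p^{\pm1}$ be the distinct eigenvalues of $D$. Rotating the corresponding eigenspaces independently defines an action of $\T^p$ on $E^c$. Expand $\psi$ on $E^c$ in a Fourier series for this action: $\psi=\sum_k\psi_k$, with $\psi_k\circ D=\lambda^k\psi_k$. On bounded sets, $\|\psi_k\|_{C^1}=O(\delta(1+|k|)^{1-r})$. Take $r>B+p+1$. By (\ref{baker}), the functions
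$$\bar\psi=\sum_{\lambda^k=1}\psi_k,\qquad u=\sum_{\lambda^k\ne1}\frac{\psi_k}{\lambda^k-1}$$
have $C^1$ norm $O(\delta)$ on bounded sets, and
$$\psi=\bar\psi+u\circ D-u\qquad\mbox{on }E^c .$$
For $z'\in W\cap\ker(U-I)$ we have $A^tz'=D^tz'$, and the ergodic averages of $f$ at $z'$ converge to $\phi(z')+\bar\psi(z')$. Hence
$$\phi(z')+\bar\psi(z')\le Q(f).$$
Taking $z'$ with $\phi(z')=1$, we also get $Q(f)\ge1-\delta$.

Let $y_t+z_t$, $0\le t<T$, be an orbit segment in $W$. Hyperbolicity on $E^s\oplus E^u$ gives $\sum_t|y_t|=O(1)$. The coordinates of $U^tz_0$ are polynomials in $t$ of degree less than $d$, bounded at the integers of $[0,T]$. They have at most $d$ intervals of monotonicity, so
$$\sum_{t<T}|(U-I)z_t|=\sum_{t<T}|U^{t+1}z_0-U^tz_0|=O(1).$$
Thus $\sum_t|z''_t|$ and $\sum_t|z_{t+1}-Dz_t|$ are $O(1)$, and the coboundary telescopes with an error $O(\delta)$. Since $\phi(y_t+z_t)\le\phi(z'_t)$, we obtain, with $C$ independent of $\delta$ and of the segment,
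$$\sum_{t<T}f(y_t+z_t)\le\sum_{t<T}\big(\phi(z'_t)+\bar\psi(z'_t)\big)+C\delta\le TQ(f)+C\delta .$$

Take $\delta<1/(C+2)$. Outside $W$, and also at $0$, we have $f\le\delta\le Q(f)-(1-2\delta)$. A periodic orbit contained in $W$ is a periodic linear orbit. By ergodicity it is $\{0\}$, which is not maximizing. Any other periodic orbit has $j\ge1$ points outside $W$, and its remaining points form at most $j$ segments in $W$. The sum of $f-Q(f)$ over it is at most $-j(1-2\delta-C\delta)<0$.\fin

\noindent{\bf Remark}. The spaces $C^{r'}$ with $1\le r'<r$, where $C^1$ now means continuously differentiable and not Lipschitz, are covered by neither argument. We leave them open.

\end{document}
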